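# The Existence of Stable Outcomes in Games with Many Players

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Bayes stable equilibrium describes players who see one another's actions and have no wish to change their own. Its existence has been known only through the existence of pure strategy Nash equilibria, which can fail with two players and arbitrarily weak interactions. We prove a general existence theorem. A game with boundedly many actions per player has a Bayes stable equilibrium whenever the players' residual uncertainty about their payoffs exceeds a constant times the largest Euclidean norm of one player's influence on the others. The constant does not depend on the number of players or on the distribution of the shocks. Interactions may be nonlinear and of either sign, and stability is exact. The threshold is sharp up to the constant. The proof rests on a new fixed point theorem for nonlinear maps on a lattice, which contains the Komlós vector balancing theorem as a linear special case.

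## 1 Introduction

Many data sets record decisions that agents have had time to reconsider. Airlines know which rivals serve a route, and households know which neighbors have adopted a technology. Koh (2023) proposes *Bayes stable equilibrium* as a model for such data. Each player must prefer her action after seeing the whole action profile and learning what she can from it.

An empirical model needs to make a prediction at each parameter value that the analyst considers. Bayes stable equilibrium may not exist, and Koh (2023, Section 2.7) notes the absence of an existence result for a broad class of empirical games. The obstacle is that randomization does not help once actions are visible. One can fall back on games that have a pure Nash equilibrium in every state. With full-support shocks, however, an entry game leaves that class as soon as one pair of spillover effects have opposite signs.

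We show that a little ignorance about one's own payoff is enough for existence. Let $R$ measure the uncertainty about payoffs that remains after the baseline signals are observed. Let $\Lambda$ measure, in Euclidean norm, how far one player can move the incentives of all the others. With at most $m$ actions per player, a Bayes stable equilibrium exists whenever

$$R\ \ge\ C\,m^{3/2}\Lambda ,$$

where $C$ is a universal constant. We assume no potential, monotonicity, symmetry or anonymity. The residual shocks must be independent, but their distributions are otherwise arbitrary.

The condition limits what a single player can do to the others. It allows the others, together, to have a very large effect on her. Suppose that each of $n$ players moves each opponent's incentives by at most $\lambda$. The total effect on a player can be of order $\lambda n$, yet uncertainty of order $\lambda\sqrt n$ suffices. We show that this order cannot be improved.

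The proof constructs a public signal under which the game has a pure Nash equilibrium at every posterior. Two requirements compete. Realized incentives must be nearly constant for all players at once. Actions must also be dispersed enough to carry information about every player's shock. Our fixed point theorem delivers both.

### Related Literature

We contribute to the study of coherent econometric models of discrete games (Tamer, 2003; Ciliberto and Tamer, 2009). The solution concept and its rational expectations interpretation are due to Koh (2023).

The closest results in game theory concern approximate stability. Kalai (2004) shows that Bayes Nash equilibria of large semi-anonymous games leave little regret with high probability. Gradwohl and Reingold (2010) and Deb and Kalai (2015) relax his assumptions. Azrieli and Shmaya (2013) show that $\lambda$-Lipschitz games with boundedly many actions have a pure profile with regret $O(\lambda\sqrt{n\log n})$, and they give a lower bound of order $\lambda\sqrt n$. We obtain zero regret with probability one, at the scale of their lower bound. Unlike Kalai, we construct an equilibrium and make no claim about a given Bayes Nash equilibrium.

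Our work also relates to discrepancy theory (Spencer, 1985; Banaszczyk, 1998). Guo, Fang and Lu (2026) proved the Komlós conjecture; see also Karingula and Lovett (2026) and, for convex order, Ercan (2026). These results concern linear maps. For binary games with pairwise interactions and a normal residual shock for every player, one could obtain existence by combining the walk of Bansal et al. (2019) with van Handel (2025). That route depends on linearity. For $N$ nonlinear Lipschitz functions, the general bounds reviewed by Avila, Rohwedder and Wennmann (2026) lose a factor $\sqrt{\log N}$.

We borrow several tools. The anticommuting matrices in our proof are a version of those in Huang (2019). Perturbing a Dirac operator by a potential that blows up at a boundary is a method from scalar curvature geometry; see Wang, Xie and Yu (2021). Our differential inequality for moment generating functions is in the spirit of the arguments of Herbst and Stein. The convex order comparison follows from Bednorz and Latała (2014) by a tensorization idea of J. Liu, as presented by van Handel (2025).

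Section 2 sets up the model. Section 3 states the existence theorem and its sharpness. Section 4 presents the fixed point theorem. Section 5 applies the results to entry games, and Section 6 concludes. Appendix A contains the proofs.

*Notation.* We write $|\cdot|$ for the Euclidean norm of a vector, $\|\cdot\|_p$ for its $\ell_p$ norm, and $\|\cdot\|$ for the operator norm of a matrix. Also, $[A,B]=AB-BA$ and $c^{\pm}=\max\{\pm c,0\}$.

## 2 Model

### 2.1 Bayes Stable Equilibrium

There are $n\ge2$ players. Player $i$ chooses $a_i\in\{0,\dots,m_i-1\}$, where $2\le m_i\le m$. A *basic game* $G$ consists of a prior on a state $\varepsilon$ and integrable payoffs $u_i(a,\varepsilon)$. An *information structure* $S$ gives the distribution of signals $t=(t_1,\dots,t_n)$ conditional on $\varepsilon$. States and signals may be finite or lie in standard Borel spaces. A *decision rule* draws an action profile $a$ conditional on $(\varepsilon,t)$.

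**Definition 1** (Koh, 2023). A decision rule is a *Bayes stable equilibrium* of $(G,S)$ if, for every $i$ and $a_i'$,

$$\mathbb E\big[u_i(a,\varepsilon)-u_i(a_i',a_{-i},\varepsilon)\mid t_i,a\big]\ge0\quad\text{almost surely.}$$

**Example 1** (Entry game). Let $a_i\in\{0,1\}$ and

$$u_i(a,\varepsilon)=a_i\Big(\beta_i+\sum_{j\ne i}\kappa_{ij}a_j+\varepsilon_i\Big).\tag{1}$$

The intercepts $\beta_i$ may depend on covariates, and the spillover effects $\kappa_{ij}$ have unrestricted signs. As in Koh (2023), nobody observes anything in $S^{null}$. In $S^{1P}$, player 1 observes $\varepsilon_1$. In $S^{private}$, each player $i$ observes $\varepsilon_i$. ∎

### 2.2 Residual Uncertainty

Let $\mathcal K=\{(i,k):2\le i\le n,\ 1\le k<m_i\}$.

**Assumption 1** (Residual uncertainty $R>0$). The state is $\varepsilon=(\omega,\eta)$, and

$$u_i(a,\varepsilon)=v_i(a,\omega)+\eta_{i,a_i},$$

where both terms are integrable and $\eta_{ik}=0$ for $(i,k)\notin\mathcal K$. Conditional on $(\omega,t)$, the variables $(\eta_{ik})_{(i,k)\in\mathcal K}$ are independent, and each has mean absolute deviation at least $R$ about its conditional mean.

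The component $\omega$ is unrestricted and can carry common shocks. Signals may be informative about $\eta$. Player 1 is exempt from the assumption, so she may know her payoffs exactly.

### 2.3 Influence

Fix $\omega$, and let $\Delta_{ik}(a_{-i})=v_i(k,a_{-i})-v_i(0,a_{-i})$ be the gain from action $k$. Write it as a pairwise part plus a general part:

$$\Delta_{ik}(a_{-i})=\sum_{j\ne i}g_{ijk}(a_j)+h_{ik}(a_{-i}).$$

This is no restriction, since $g=0$ is allowed. Choose numbers $\kappa_{ij}$ and $\lambda_{ij}\ge0$ such that, for every $k$, a change in $a_j$ alone moves $g_{ijk}$ by at most $|\kappa_{ij}|$ and $h_{ik}$ by at most $\lambda_{ij}$. Put

$$\lambda_i=\max_j\lambda_{ij},\qquad \tilde\lambda_{ij}=\lambda_{ij}\Big(1+\log\frac{\lambda_i}{\lambda_{ij}}\Big),\tag{2}$$

with $\tilde\lambda_{ij}=0$ when $\lambda_{ij}=0$.

**Definition 2** (Influence). The payoffs $v$ have *influence at most* $\Lambda$ if these choices can be made so that

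$$\sum_{i\ne j}\big(\kappa_{ij}^2+\tilde\lambda_{ij}^2\big)\le\Lambda^2\quad\text{for every player }j.$$

The logarithm in (2) matters only when the nonlinear effects on a player have very different sizes. It plays no role in the following three cases.

- In the entry game (1), we can take $\Lambda=\max_j(\sum_{i\ne j}\kappa_{ij}^2)^{1/2}$.
- If each opponent moves each gain by at most $\lambda$, we can take $\Lambda=\lambda\sqrt n$.
- Suppose that each player has at most $d$ neighbors in an undirected network, that only neighbors affect her gains, and that each moves them by at most $L/d$. Then we can take $\Lambda=L/\sqrt d$, however large the network is.

## 3 Existence of Bayes Stable Equilibrium

### 3.1 Main Result

**Theorem 1** (Existence). *There is a universal constant $C$ with the following property. Suppose that Assumption 1 holds and that $v(\cdot,\omega)$ has influence at most $\Lambda$ for every $\omega$. If*

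$$R\ge C\,m^{3/2}\Lambda,$$

*then $(G,S)$ has a Bayes stable equilibrium. It can be chosen so that no player wants to deviate even after learning $(\omega,t,a)$.*

The equilibrium can be read as a rational expectations equilibrium in which the players receive an additional public signal (Koh, 2023, Theorem 1). In the network case, the required uncertainty tends to zero as the degree grows. This is so for every fixed interaction strength $L$, uniformly in the size of the network.

Exact stability is stronger than the existence of an approximate pure equilibrium. Indeed, apply Theorem 1 with constant $\omega$, no signals and shocks $\eta_{ik}=\pm R$. Every profile that is played then has regret at most $2R$ under $v$. The theorem further requires a distribution over such profiles for which Bayesian updating cancels all regret.

### 3.2 Sharpness

**Theorem 2** (Sharpness).

1. *For every $d\ge4096$ and $\lambda>0$, there is an entry game (1) with $2d$ players, $|\kappa_{ij}|\le2\lambda$, and influence at most $\Lambda=2\lambda\sqrt d$ that has the following property. If $\mathbb E|\varepsilon_i|<\Lambda/1024$ for all $i$, there is no Bayes stable equilibrium under any information structure.*
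2. *Suppose that $\kappa_{12}>0>\kappa_{21}$ in (1) and that $\varepsilon$ has full support on $\mathbb R^n$. Then there is no Bayes stable equilibrium under $S^{private}$.*

Part 1 adapts the example of Azrieli and Shmaya (2013). It shows that, for fixed $m$, only the constant in Theorem 1 can be improved. It also shows that the Euclidean norm in Definition 2 cannot be replaced by an $\ell_p$ norm with $p>2$. Part 2, with $n=2$, shows that the exemption granted to player 1 cannot be extended to a second player, however weak the interactions are.

## 4 A Fixed Point Theorem on the Lattice

A standard existence proof finds incentives $z$ and choice probabilities $s(z)$ that reproduce $z$ on average. Stability requires the incentives to be close to $z$ at every realized profile. Independent randomization does not achieve this, because among many players some will face a large deviation.

Let $X=\{0,1,\dots,M\}^d$ with $M\ge1$, and partition the $d$ coordinates into blocks $B_j$. We say that $F:X\to\mathbb R^N$ has *influence at most* $\Lambda$ if its components can be written as

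$$F_r(x)=\sum_jg_{rj}(x_{B_j})+h_r(x)+\rho_r(x)$$

with the following bounds. A change within block $j$ moves $g_{rj}$ by at most $|\kappa_{rj}|$ and $h_r$ by at most $\lambda_{rj}$. The remainder satisfies $|\rho_r|\le\mu_r$. With $\tilde\lambda$ as in (2),

$$\sum_r\big(\kappa_{rj}^2+\tilde\lambda_{rj}^2+\mu_r^2\big)\le\Lambda^2\quad\text{for every }j.\tag{3}$$

The remainder will absorb the best response of player 1.

**Theorem 3** (Fixed point). *Let $F:X\to\mathbb R^N$ have influence at most $\Lambda>0$, and let $s:\mathbb R^N\to[\frac12,M-\frac12]^d$ be continuous. There exist $z\in\mathbb R^N$ and a random point $x\in X$ such that:*

1. *$\mathbb E\,x=s(z)$;*
2. *$\|F(x)-z\|_\infty\le130\Lambda$ and $\|x-s(z)\|_\infty\le52$ with probability one;*
3. *$\mathbb E\exp\big(\theta\cdot(x-s(z))\big)\le\exp(52|\theta|^2)$ for all $\theta\in\mathbb R^d$.*

None of the constants depends on $d$, $N$ or $M$. Part 2 keeps all incentives near $z$. Part 3 says that $x$ nevertheless obeys the tail bounds of a vector with independent coordinates. This is what allows a multiple of $x-s(z)$ to be a posterior mean of independent shocks.

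To see the link with vector balancing, take $M=1$, $s\equiv\frac12$ and $F(x)=Vx$, where the columns of $V$ have norm at most one. Parts 1 and 2 give signs $2x-\mathbf 1$ with $\|V(2x-\mathbf 1)\|_\infty\le520$. This is the Komlós bound of Guo, Fang and Lu (2026), with a worse constant.

The proof builds a family of self-adjoint matrices indexed by $z$ and by a vector $w$ of multipliers. For topological reasons, one matrix in the family is singular. The squared moduli of a unit null vector define the law of $x$. Two identities satisfied by this vector yield parts 2 and 3.

## 5 Application: Entry Games with Normal Shocks

Consider the entry game (1) with $\varepsilon\sim N(0,\Omega)$. Let $S^{\tau}$ be the information structure in which everyone observes $\varepsilon_1$ and all the variables $\varepsilon_i+\nu_i$ for $i\ge2$. The noise terms $\nu_i\sim N(0,\tau^2)$ are independent of each other and of $\varepsilon$.

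**Corollary 1** (Coherency). *There is a universal constant $C'$ with the following property. Suppose that the eigenvalues of $\Omega$ are at least $\tau^2>0$ and that*

$$\tau\ge C'\max_j\Big(\sum_{i\ne j}\kappa_{ij}^2\Big)^{1/2}.$$

*Then, for all intercepts $\beta$, a Bayes stable equilibrium exists under each of $S^{\tau}$, $S^{1P}$ and $S^{null}$.*

On this region of the parameter space, the model makes a prediction at every covariate value. A parameter can therefore leave the identified set only by conflicting with the data. Bounds for counterfactual changes in covariates are always well defined.

The contrast with $S^{private}$ is sharp. By Theorem 2.2, that model, and hence the complete information pure Nash model, has no equilibrium once two spillovers between a pair of firms have opposite signs. When individual influence is small, a correspondingly small amount of noise in the firms' information restores existence.

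## 6 Conclusion

Stable outcomes exist whenever residual payoff uncertainty is large enough relative to each player's influence, and the Euclidean norm is the right measure of that influence in the worst case.

Some questions remain. Our constant $C$ is large and not explicit, so the theorem is informative about games with many small interactions and does not replace a numerical check in a given duopoly. We have not optimized the dependence on $m$ or the logarithm in (2). Finally, the proof is topological and gives no efficient algorithm.

# Appendix

## A Proofs

The proof of Theorem 1 uses Theorem 3, which is proved independently in Section A.3.

### A.1 Proof of Theorem 1

We first record when a random vector is a posterior mean of independent signs. We claim no novelty for this lemma.

**Lemma 1.** *There is a universal constant $C_0$ with the following property. Let $U$ be a random vector in $\mathbb R^d$ with finite support, $\|U\|_\infty\le1$, and $\mathbb Ee^{\theta\cdot U}\le e^{|\theta|^2/2}$ for all $\theta$. For every $c\ge C_0$, we can couple $U$ with a uniform $\xi\in\{-1,1\}^d$ so that $\mathbb E[c\xi\mid U]=U$.*

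*Proof.* For a finite set $Q\subset\mathbb R^d$, let $b(Q)=\mathbb E\max_{q\in Q}q\cdot\xi$. Let $\gamma(Q)$ be the same quantity with a standard normal vector in place of $\xi$. We use two theorems, in which $C_1$ and $C_2$ are universal.

- Bednorz and Latała (2014): $Q\subset Q_1+Q_2$ for some sets with $\sup_{q\in Q_1}\|q\|_1\le C_1b(Q)$ and $\gamma(Q_2)\le C_1b(Q)$. We may take both sets finite.
- Talagrand (1987): the bound on $\mathbb Ee^{\theta\cdot U}$ implies $\mathbb E\max_{q\in Q_2}q\cdot U\le C_2\gamma(Q_2)$.

With $C_0=C_1(1+C_2)$ and $c\ge C_0$, these give

$$\mathbb E\max_{q\in Q}q\cdot U\le\mathbb E\max_{q\in Q}q\cdot c\xi .\tag{4}$$

The concatenation of $p$ independent copies of $U$ satisfies the same hypotheses, so (4) applies to it too.

Let $\phi:\mathbb R^d\to\mathbb R$ be convex. At each $u$ in the support of $U$, choose a subgradient $g(u)$ and put $\ell(u)=g(u)\cdot u-\phi(u)$. Then $g(u)\cdot u'\le\phi(u')+\ell(u)$ for all $u'$. For $\delta>0$, let $Q$ consist of the vectors $(g(u_1),\dots,g(u_p))$ with $\sum_k\ell(u_k)\le p(\mathbb E\ell(U)+\delta)$.

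For $p$ copies, the right side of (4) is at most $p(\mathbb E\phi(c\xi)+\mathbb E\ell(U)+\delta)$. By the law of large numbers, $(g(U_1),\dots,g(U_p))\in Q$ with probability tending to one. All the inner products are $O(p)$, so the left side is at least

$$p\,\mathbb E[g(U)\cdot U]-o(p)=p\big(\mathbb E\phi(U)+\mathbb E\ell(U)\big)-o(p).$$

Letting $p\to\infty$ and then $\delta\to0$ gives $\mathbb E\phi(U)\le\mathbb E\phi(c\xi)$. By Strassen (1965), this inequality for all convex $\phi$ is equivalent to the existence of the coupling. □

We may assume $\Lambda>0$. Put $\Lambda'=\sqrt{3m}\,\Lambda$ and $L=260m\Lambda'$. Take $C=104\cdot260\sqrt3\,C_0$, so that the hypothesis of Theorem 1 gives $R/2\ge52LC_0$.

**Step 1: Binary shocks.** Fix payoffs $v$ with influence at most $\Lambda$. For $\xi\in\{-1,1\}^{\mathcal K}$, set $\xi_{ik}=0$ outside $\mathcal K$. We claim that there are conditional probabilities $q(a\mid\xi)$ such that, for all $i$, $a$ and $a_i'$,

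$$\sum_\xi q(a\mid\xi)\Big[v_i(a)-v_i(a_i',a_{-i})+\tfrac R2\big(\xi_{i,a_i}-\xi_{i,a_i'}\big)\Big]\ge0.\tag{5}$$

Let $X=\{0,\dots,M\}^{\mathcal K}$ with $M$ even, and form one block for each player $i\ge2$. Define scores

$$\chi_{i0}(x)=0,\qquad \chi_{ik}(x)=x_{ik}-\frac M2+\frac km\quad(k\ge1).$$

Any two scores of the same player differ by at least $1/m$. For $i\ge2$, let $a_i(x)$ be the action with the highest score. Let $a_1(x)$ be player 1's smallest best response to $a_{-1}(x)$ under $v_1$.

Define $F_{ik}(x)=\Delta_{ik}(a_{-i}(x))$ for $(i,k)\in\mathcal K$. This equals the gain with $a_1$ fixed at 0, plus a remainder bounded by $|\kappa_{i1}|+\lambda_{i1}$. The left side of (3) is therefore at most $(m-1)(\Lambda^2+2\Lambda^2)$. Hence $F$ has influence at most $\Lambda'$, for every $M$.

Let $s_{ik}(z)$ be $M/2-k/m+z_{ik}/L$, truncated to $[\frac12,M-\frac12]$. Choose $M$ so large that there is no truncation when $\|z\|_\infty\le\max|\Delta_{ik}|+130\Lambda'$. Take $z$ and $x$ from Theorem 3. By part 2 of that theorem, there is no truncation at $z$.

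Put $e=L(x-s(z))$, with $e_{ik}=0$ outside $\mathcal K$. For $(i,k)\in\mathcal K$,

$$F_{ik}(x)+e_{ik}=L\chi_{ik}(x)+\big(F_{ik}(x)-z_{ik}\big).$$

The last term is at most $130\Lambda'=L/(2m)$ in absolute value. For $k=0$, the gain and the score are both zero. Thus $a_i(x)$ maximizes $v_i(k,a_{-i}(x))+e_{ik}$ over $k$. The same holds for player 1 by construction.

The vector $U=(x-s(z))/52$ satisfies the hypotheses of Lemma 1, and it determines $x$. Taking $c=R/(104L)\ge C_0$, we obtain a coupling with $\mathbb E[\frac R2\xi\mid x]=e$. The conditional law of $a(x)$ given $\xi$ then satisfies (5).

**Step 2: General shocks.** Condition on $(\omega,t)$. Let $\bar\eta$ be the conditional mean of $\eta$, and put $\zeta=\eta-\bar\eta$. The payoffs $v_i(a,\omega)+\bar\eta_{i,a_i}$ have influence at most $\Lambda$. By Step 1, the solutions $q$ of (5) for these payoffs form a nonempty polytope. Select its point of least norm. This point is a semialgebraic, hence Borel, function of the coefficients.

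Given $(\varepsilon,t)$, draw independent signs $\xi_{ik}$, $(i,k)\in\mathcal K$, with

$$\Pr(\xi_{ik}=1\mid\varepsilon,t)=\frac12+\frac{R\,\big(\operatorname{sgn}\zeta_{ik}-\mathbb E[\operatorname{sgn}\zeta_{ik}\mid\omega,t]\big)}{4\,\mathbb E[\,|\zeta_{ik}|\mid\omega,t]}.$$

By Assumption 1, this number lies in $[0,1]$. Conditional on $(\omega,t)$, the pairs $(\zeta_{ik},\xi_{ik})$ are independent, each sign is uniform, and $\zeta_{ik}1\{\xi_{ik}=1\}$ has mean $R/4$. Therefore $\mathbb E[\zeta\mid\omega,t,\xi]=\frac R2\xi$.

Finally, draw $a$ from $q(\cdot\mid\xi)$. Inequality (5) says that no deviation is profitable conditional on $(\omega,t,a)$. Taking expectations conditional on $(t_i,a)$ gives Definition 1. □

### A.2 Proof of Theorem 2

1\. Let $V$ be a $d\times d$ matrix of independent uniform signs, and fix $y\in\{-1,1\}^d$. The entries of $Vy$ are independent. Their possible values are spaced by 2, and each has probability at most $d^{-1/2}$. An entry is thus smaller than $\sqrt d/64$ in absolute value with probability at most $1/64+d^{-1/2}\le1/32$.

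The probability that at least $d/2$ entries are this small for some $y$ is at most $4^d\,32^{-d/2}<1$. We can therefore fix $V$ with $\|Vy\|_1\ge d^{3/2}/128$ for all $y$.

Divide the players into two groups of size $d$, and put $y_i=2a_i-1$. Write $y'$ and $y''$ for the sign vectors of the two groups. Let $u_i=a_i(\Delta_i+\varepsilon_i)$, where the vector of gains is $\lambda Vy''$ for the first group and $-\lambda V^{\top}y'$ for the second. This game has the form (1), with influence at most $2\lambda\sqrt d$. Since $\sum_iy_i\Delta_i=0$, every profile satisfies

$$\sum_i(y_i\Delta_i)^-=\frac12\sum_i|\Delta_i|\ge\frac{\lambda d^{3/2}}{256}=2d\cdot\frac{\Lambda}{1024}.$$

In a Bayes stable equilibrium, $(y_i\Delta_i)^-\le|\mathbb E[\varepsilon_i\mid t_i,a]|$. Taking expectations gives $\sum_i\mathbb E|\varepsilon_i|\ge2d\Lambda/1024$, contrary to the hypothesis. □

2\. Under $S^{private}$, each player knows her own payoff function and sees $a$. A Bayes stable equilibrium must therefore select a pure Nash equilibrium almost surely. With positive probability, staying out is strictly dominant for all $i\ge3$, while

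$$-\kappa_{12}<\beta_1+\varepsilon_1<0<\beta_2+\varepsilon_2<-\kappa_{21}.$$

On this event, player 1 enters exactly when player 2 does, and player 2 enters exactly when player 1 does not. There is no pure Nash equilibrium. □

### A.3 Proof of Theorem 3

#### Commutator estimates

**Lemma 2.** *Let $A$ be a square matrix and $H$ a real diagonal matrix with entries $H_y$.*

1. *If $|H_y-H_{y'}|\le\lambda$ whenever $A_{yy'}\ne0$, then $\|[A,H]\|\le\lambda\|A\|$.*
2. *If $\phi'(t)=\int e^{ibt}\,\varpi(db)$ for a finite positive measure $\varpi$, then $\|[A,\phi(H)]\|\le\phi'(0)\|[A,H]\|$.*
3. *If $|H_y|<\pi/2$ for all $y$, then $[A,\tan H]=(\sec H)B(\sec H)$ with $\|B\|\le\|[A,H]\|$.*

*Proof.* Bernstein's inequality (Boas, 1954, Chapter 11) states that a finite sum $P(t)=\sum_kc_ke^{ib_kt}$ with real $|b_k|\le\lambda$ satisfies $\sup_{\mathbb R}|P'|\le\lambda\sup_{\mathbb R}|P|$. For unit vectors $f$ and $g$, apply it to $P(t)=\langle f,e^{-itH}Ae^{itH}g\rangle$. Since $|P|\le\|A\|$ and $P'(0)=i\langle f,[A,H]g\rangle$, part 1 follows.

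Part 2 follows from the identity

$$[A,\phi(H)]=\int\!\!\int_0^1e^{ibtH}[A,H]\,e^{ib(1-t)H}\,dt\,\varpi(db),$$

which holds entry by entry. For part 3, take $B=\frac12\int_{-1}^1e^{-itH}[A,H]e^{itH}dt$. Its entries are $A_{yy'}\sin(H_{y'}-H_y)$, as required by the formula for a difference of tangents. □

#### Anticommuting matrices

Let $Y=\{0,\dots,2M\}^d$, and map $Y$ onto $X$ by $x_\ell=\lfloor y_\ell/2\rfloor$. We identify functions on $X$ or $Y$ with diagonal matrices on $\mathbb C^Y$. Let $J=(-1)^{y_1+\dots+y_d}$. Then $\operatorname{tr}J=1$.

Define two matrices on $\mathbb C^{\{0,\dots,2M\}}$.

- $P^+$ exchanges the basis vectors $2k$ and $2k+1$ for $0\le k<M$, and annihilates the basis vector $2M$.
- $P^-$ exchanges the basis vectors $2k-1$ and $2k$ for $1\le k\le M$, and annihilates the basis vector $0$.

Let $P_\ell^\pm$ be $P^\pm$ acting on coordinate $\ell$, multiplied by $(-1)^{y_1+\dots+y_{\ell-1}}$. For $w\in\mathbb R^d$, put

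$$A_\ell=w_\ell^+P_\ell^++w_\ell^-P_\ell^-,\qquad A=\sum_{\ell}A_\ell .$$

Each $A_\ell$ is self-adjoint, is continuous in $w$, and changes the parity of $y_\ell$. Hence the $A_\ell$ anticommute with each other and with $J$. Moreover, $A_\ell^2=w_\ell^2(1-\Pi_\ell)$, where $\Pi_\ell=1\{y_\ell=2M\}$ if $w_\ell\ge0$ and $\Pi_\ell=1\{y_\ell=0\}$ otherwise. For a set $B$ of coordinates, $A_B=\sum_{\ell\in B}A_\ell$ therefore has norm at most $|w_B|$.

Let the $B_j$ be any disjoint sets of coordinates, and let $g_j$ depend only on $x_{B_j}$. Then $g_j$ commutes with $A_\ell$ for $\ell\notin B_j$. The matrices $[A,g_j]=[A_{B_j},g_j]$ are consequently skew-adjoint and anticommute, which gives

$$\Big\|\sum_j[A,g_j]\Big\|^2\le\sum_j\big\|[A_{B_j},g_j]\big\|^2.\tag{6}$$

**Lemma 3.** *We have $\|[A,x_\ell]\|\le|w_\ell|$ and $\sum_r\|[A,F_r]\|^2\le25\Lambda^2|w|^2$.*

*Proof.* The first claim is Lemma 2.1 applied to $A_\ell$. For the second, write $W_j=|w_{B_j}|$. By (6) and Lemma 2.1, the commutator of $A$ with $\sum_jg_{rj}$ has norm at most $(\sum_j\kappa_{rj}^2W_j^2)^{1/2}$. Also $\|[A,\rho_r]\|\le2\mu_r|w|$.

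To treat $h_r$, group the blocks into the sets $I_k=\{j:e^{-k-1}\lambda_r<\lambda_{rj}\le e^{-k}\lambda_r\}$, $k\ge0$. Blocks with $\lambda_{rj}=0$ contribute nothing. For $j\in I_k$, we have $e^{-k}\lambda_r\le e\tilde\lambda_{rj}/(1+k)$. Apply Lemma 2.1 to $\sum_{j\in I_k}A_{B_j}$, and then use the Cauchy–Schwarz inequality:

$$\|[A,h_r]\|\le\sum_{k\ge0}\frac e{1+k}\Big(\sum_{j\in I_k}\tilde\lambda_{rj}^2W_j^2\Big)^{1/2}\le4\Big(\sum_j\tilde\lambda_{rj}^2W_j^2\Big)^{1/2}.$$

Combining the three bounds gives $\|[A,F_r]\|^2\le21\sum_j(\kappa_{rj}^2+\tilde\lambda_{rj}^2+\mu_r^2)W_j^2$. Now sum over $r$ and use (3). □

#### A singular matrix

We use Bott periodicity in the following form (Atiyah, Bott and Shapiro, 1964). For even $K$, there are anticommuting self-adjoint matrices $\gamma_0,\dots,\gamma_K$ on $\mathbb S=\mathbb C^{2^{K/2}}$ with $\gamma_l^2=1$. Let $\mathbb S^\pm$ be the eigenspaces of $\gamma_0$. The map

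$$v\mapsto\gamma(v)=\sum_{l=1}^Kv_l\gamma_l:\ \mathbb S^+\to\mathbb S^-,\qquad|v|=1,$$

represents a generator of the stable homotopy group $\pi_{K-1}(GL(\mathbb C))\cong\mathbb Z$. Classes in this group add under direct sums and change sign under adjoints.

On $\mathbb C^Y\otimes\mathbb S$, put $\Gamma_l=J\otimes\gamma_l$, and let matrices on $\mathbb C^Y$ act on the first factor. The $\Gamma_l$ are self-adjoint and square to one. They anticommute with each other and with $A$, and they commute with functions on $Y$.

**Lemma 4.** *Let $D(v)$, $v\in\mathbb R^K$, be a continuous family of matrices that anticommute with $\Gamma_0$. If $D(v)-\sum_{l=1}^Kv_l\Gamma_l$ is bounded, then some $D(v)$ is singular.*

*Proof.* Let $D^+(v)$ be the restriction of $D(v)$ that maps the $+1$ eigenspace of $\Gamma_0$ to the $-1$ eigenspace. These spaces have equal dimension. On a large sphere, the straight-line homotopy joins $D^+$ to the restriction of $\sum_lv_l\Gamma_l$ through invertible maps.

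That restriction is a direct sum. It has one copy of $\gamma(v)$ for each $y$ with $J_y=1$, and one copy of $-\gamma(v)^*$ for each $y$ with $J_y=-1$. Its class is $\operatorname{tr}J=1$ times the generator. If every $D(v)$ were invertible, $D^+$ would extend over the ball and its class would be zero. □

#### Construction of the distribution

Let $H_1,\dots,H_{N'}$ list the functions $F_1/(5\Lambda),\dots,F_N/(5\Lambda)$ and $x_1,\dots,x_d$. Add the zero function if needed to make $K=d+N'$ even. By Lemma 3, $\sum_r\|[A,H_r]\|^2\le2|w|^2$.

Let $\phi$ be the odd function with $\phi'(t)=\frac\pi{26}(1-|t|/26)^+$. It has the sign of $t$ and equals $\pi/2$ for $t\ge26$. Its derivative is the Fourier transform of a nonnegative Fejér kernel, so Lemma 2.2 applies. Put $c_r=\frac\pi{26}\|[A,H_r]\|$. These numbers are continuous in $w$, and

$$\sum_rc_r^2\le|w|^2/32.\tag{7}$$

Fix a number $W$ larger than $64\sqrt K$ and larger than every $|H_r(x)|$. Fix also $\tau\in(0,1)$. For $v\in\mathbb R^K$, let $(w,\zeta)\in\mathbb R^d\times\mathbb R^{N'}$ be the nearest point of $[-W,W]^K$, and put $\nu=v-(w,\zeta)$. Define

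$$z=5\Lambda(\zeta_1,\dots,\zeta_N),\qquad p=s(z),\qquad\alpha_\ell=1+\frac{|w_\ell|}2,\qquad\Theta_r=\tau\phi(\zeta_r-H_r).$$

Define real functions on $Y$ by

$$T_\ell=\alpha_\ell(x_\ell-p_\ell)+\nu_\ell\quad(\ell\le d),\qquad T_{d+r}=(1+c_r)\tan\Theta_r+\nu_{d+r}\quad(r\le N').$$

The self-adjoint family

$$D(v)=A+\sum_{l=1}^KT_l\Gamma_l$$

satisfies the hypotheses of Lemma 4. Choose $v$ and a unit vector $f$ with $D(v)f=0$. Regard $f$ as a function from $Y$ to $\mathbb S$, and give $y$ probability $|f(y)|^2$. Then $\mathbb Eh=\langle f,hf\rangle$ for every function $h$ on $Y$.

Since $D\Gamma_l+\Gamma_lD=2T_l$, we have $\mathbb ET_l=0$. If $\nu_{d+r}>0$, then $\zeta_r=W$ and $T_{d+r}>0$ everywhere, which is impossible. Negative values are excluded in the same way. Hence $\nu_{d+r}=0$ for all $r$.

#### The first identity: uniform bounds

Expanding $\langle f,D^2f\rangle=0$ gives

$$0=\sum_{\ell\le d}w_\ell^2\,\mathbb E(1-\Pi_\ell)+\sum_{l\le K}\Big(\mathbb ET_l^2-\langle f,\Gamma_l[A,T_l]f\rangle\Big).\tag{8}$$

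Consider $\ell\le d$. The number $\nu_\ell$ is zero or has the sign of $w_\ell$, and $\frac12\le p_\ell\le M-\frac12$. Thus $|T_\ell|\ge\alpha_\ell/2\ge|w_\ell|/4$ wherever $\Pi_\ell=1$. The matrix $[A,T_\ell]=\alpha_\ell[A_\ell,x_\ell]$ has norm at most $\alpha_\ell|w_\ell|$, and it vanishes when multiplied by $\Pi_\ell$ on either side. The terms of (8) with index $\ell$ therefore sum to at least

$$\big(w_\ell^2-\alpha_\ell|w_\ell|\big)\mathbb E(1-\Pi_\ell)+\frac{w_\ell^2}{16}\mathbb E\Pi_\ell\ \ge\ \frac{w_\ell^2}{16}-|w_\ell|.$$

Next consider $l=d+r$. Lemma 2.2 gives $\|[A,\Theta_r]\|\le c_r$. By Lemma 2.3,

$$|\langle f,\Gamma_l[A,T_l]f\rangle|\le(1+c_r)c_r\,\mathbb E\sec^2\Theta_r.$$

Since $\sec^2=1+\tan^2$, the term of (8) with this index is at least $\mathbb E\tan^2\Theta_r-c_r-c_r^2$.

Summing these bounds and using (7), we obtain

$$\sum_r\mathbb E\tan^2\Theta_r+\frac{|w|^2}{32}\le\|w\|_1+\sum_rc_r\le2\sqrt K\,|w|.$$

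It follows that $|w|\le64\sqrt K<W$, so $\nu=0$. Now $\mathbb ET_\ell=0$ says that $\mathbb Ex=p$. We also have the following bound, which does not depend on $\tau$:

$$\sum_r\mathbb E\tan^2\Theta_r\le128K.\tag{9}$$

#### The second identity: moment generating functions

For $\theta\in[-1,1]^d$, put

$$Z=e^{\theta\cdot(x-p)},\qquad\Gamma=\sum_{\ell\le d}\alpha_\ell\theta_\ell\Gamma_\ell,\qquad b^2=\sum_\ell\alpha_\ell^2\theta_\ell^2=\|\Gamma\|^2.$$

Expanding $\langle f,(D\Gamma Z+\Gamma ZD)f\rangle=0$ gives

$$2\sum_\ell\alpha_\ell^2\theta_\ell\,\mathbb E[(x_\ell-p_\ell)Z]=\langle f,\Gamma[A,Z]f\rangle.\tag{10}$$

Across a nonzero entry of $A_\ell$, only $x_\ell$ can change, and it changes by $0$ or $\pm1$. Hence

$$[A,Z]=Z^{1/2}BZ^{1/2},\qquad B=\sum_\ell2\sinh(\theta_\ell/2)\,[A_\ell,x_\ell].$$

We have $|2\sinh(\theta_\ell/2)|\le2|\theta_\ell|$ and $|w_\ell|\le2\alpha_\ell$, so (6) gives $\|B\|\le4b$. The right side of (10) is therefore at most $4b^2\,\mathbb EZ$. With $\Psi(\theta)=\log\mathbb EZ$, we conclude that

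$$\sum_\ell\alpha_\ell^2\theta_\ell\,\partial_\ell\Psi(\theta)\le2\sum_\ell\alpha_\ell^2\theta_\ell^2 .$$

The path $\theta_\ell(t)=e^{-\alpha_\ell^2t}\theta_\ell$ stays in $[-1,1]^d$ and tends to zero. Along it, the left side equals $-\frac{d}{dt}\Psi(\theta(t))$. Integrating over $t\ge0$ yields

$$\Psi(\theta)\le|\theta|^2\qquad\text{for }\theta\in[-1,1]^d.\tag{11}$$

#### Passing to the limit

Let $\tau\to1$ along a sequence on which $\zeta$ and the law of $x$ converge. By continuity of $s$, the equality $\mathbb Ex=s(z)$ and inequality (11) hold in the limit. This proves part 1.

Suppose that a point $x$ with positive limiting probability had $|\zeta_r-H_r(x)|\ge26$ for some $r$. Then $\tan^2\Theta_r(x)$ would diverge along the sequence, contradicting (9). Thus $|H_r(x)-\zeta_r|<26$ for all $r$ with probability one. For $r\le N$, this gives $\|F(x)-z\|_\infty\le130\Lambda$. It also confines each $x_\ell$, and hence its mean, to an interval of length 52. This proves part 2.

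Finally, write any $\theta\in\mathbb R^d$ as $\theta'+\theta''$, where $\theta'$ keeps the coordinates of absolute value at most one. Then

$$\theta''\cdot(x-s(z))\le52\|\theta''\|_1\le52|\theta''|^2.$$

Together with (11) for $\theta'$, this proves part 3. □

### A.4 Proof of Corollary 1

Write $\varepsilon=\omega+\eta$, where $\eta_1=0$ and $\eta_2,\dots,\eta_n$ are independent $N(0,\tau^2)$. The vector $\omega$ is independent of $\eta$ and normal with covariance $\Omega-\tau^2\operatorname{diag}(0,1,\dots,1)$.

Under each of the three information structures, $\eta_2,\dots,\eta_n$ are independent and normal conditional on $(\omega,t)$, with variance at least $\tau^2/2$. Assumption 1 therefore holds with $R=\tau/\sqrt\pi$. Apply Theorem 1 with $m=2$ and $C'=2^{3/2}\sqrt\pi\,C$. Averaging the resulting decision rule over $(\omega,\eta)$ conditional on $(\varepsilon,t)$ preserves the joint law of $(\varepsilon,t,a)$, and so gives an equilibrium of the original game. □
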